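# Existence of steady flows of nematic liquid crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary Ericksen–Leslie equations in dimension three, with the Oseen–Frank energy, the Leslie stress and a director of unit length. For arbitrary positive Frank constants and dissipative viscosities, we prove that in a strictly star-shaped domain every body force and every anchoring datum admit a steady weak solution. If the force is smooth, the solution is smooth outside a closed set of finite length.

**Contents.** 1. Introduction. 2. Preliminaries. 3. An $\varepsilon$-regularity theorem for the penalised Oseen–Frank equation. 4. A priori estimates for penalised steady flows. 5. Proof of Theorem 1.1.

## 1. Introduction

This paper concerns the steady motion of an incompressible nematic liquid crystal in a bounded smooth domain $\Omega\subset\mathbb R^3$ under a body force $f$. In the theory of Ericksen [Eri61] and Leslie [Les68], the velocity $u$, the pressure $P$ and the director $d:\Omega\to\mathbb S^2$ satisfy
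$$
\left\{\begin{aligned}
&u\cdot\nabla u+\nabla P=\operatorname{div}\sigma-(\nabla d)^Th+f,\qquad \operatorname{div}u=0,\\
&h=\gamma_1N+\gamma_2\Pi_dAd,\\
&u|_{\partial\Omega}=0,\qquad d|_{\partial\Omega}=d_0.
\end{aligned}\right.\tag{1.1}
$$
Here $(\nabla u)_{ij}=\partial_ju_i$ has symmetric part $A$ and skew part $\omega$, and $(\operatorname{div}\sigma)_i=\partial_j\sigma_{ij}$. We write $\Pi_d=I-d\otimes d$ and $N=u\cdot\nabla d-\omega d$. The Leslie stress is
$$
\sigma=\alpha_1(d\cdot Ad)\,d\otimes d+\alpha_2N\otimes d+\alpha_3d\otimes N+\alpha_4A+\alpha_5Ad\otimes d+\alpha_6d\otimes Ad,
$$
and $\gamma_1=\alpha_3-\alpha_2$, $\gamma_2=\alpha_6-\alpha_5$. Our only assumption on the viscosities is that they are dissipative: for some $c>0$,
$$
\mathcal D:=\sigma:A+N\cdot(\gamma_1N+\gamma_2Ad)\ge c\,(|A|^2+|N|^2)\tag{1.2}
$$
for all unit vectors $d$, all $N\perp d$ and all symmetric traceless $A$. In particular $\gamma_1>0$. Parodi's relation is not needed.

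The molecular field $h$ comes from the Oseen–Frank energy density
$$
\tfrac{k_1}2(\operatorname{div}d)^2+\tfrac{k_2}2(d\cdot\operatorname{curl}d)^2+\tfrac{k_3}2|d\times\operatorname{curl}d|^2,\qquad k_1,k_2,k_3>0.
$$
Let $k_0=\min k_i$. As in [HKL86], we add the null Lagrangian $\frac{k_0}2(\operatorname{tr}((\nabla d)^2)-(\operatorname{div}d)^2)$, which does not affect the equations. The density becomes $W(d,\nabla d)$, where $W(y,p)=\frac{k_0}2|p|^2+V(y,p)$ and
$$
V(d,\nabla d)=\tfrac{k_1-k_0}2(\operatorname{div}d)^2+\tfrac{k_2-k_0}2(d\cdot\operatorname{curl}d)^2+\tfrac{k_3-k_0}2|d\times\operatorname{curl}d|^2 .
$$
Thus $V(y,\cdot)$ is a nonnegative quadratic form, and
$$
h=\Pi_d\big(\operatorname{div}W_p(d,\nabla d)-W_y(d,\nabla d)\big).
$$
Where $d$ is of class $H^2$, Ericksen's identity $\operatorname{div}((\nabla d)^TW_p)=(\nabla d)^Th+\nabla W$ holds. There, the elastic force in (1.1) is the divergence of the Ericksen stress $-(\nabla d)^TW_p$, up to a change of pressure.

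Let $\mathcal V$ be the space of divergence-free fields in $H^1_0(\Omega,\mathbb R^3)$. A *weak solution* of (1.1) consists of $u\in\mathcal V$, $d\in H^1(\Omega,\mathbb S^2)$ with trace $d_0$, and $h\in L^2(\Omega,\mathbb R^3)$, such that the second line of (1.1) holds almost everywhere and
$$
\int_\Omega W_p(d,\nabla d):\nabla(d\times\varphi)+\big(W_y(d,\nabla d)+h\big)\cdot(d\times\varphi)=0,\tag{1.3}
$$
$$
\int_\Omega(\sigma-u\otimes u):\nabla\varphi+h\cdot(\varphi\cdot\nabla d)=\langle f,\varphi\rangle.\tag{1.4}
$$
We require (1.3) for all $\varphi\in C_c^\infty(\Omega,\mathbb R^3)$, and (1.4) for all such $\varphi$ with $\operatorname{div}\varphi=0$.

Leray [Ler33] proved that the steady Navier–Stokes equations can be solved for forces of any size. We prove the corresponding statement for (1.1). We call $\Omega$ *strictly star-shaped* if, for a suitable origin, its outer normal $\mathbf n$ satisfies $x\cdot\mathbf n>0$ on $\partial\Omega$. Every bounded smooth convex domain has this property.

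**Theorem 1.1.** *Let $\Omega\subset\mathbb R^3$ be bounded, smooth and strictly star-shaped. Let $k_1,k_2,k_3>0$ and assume (1.2). Then for every $f\in H^{-1}(\Omega,\mathbb R^3)$ and every $d_0\in H^1(\partial\Omega,\mathbb S^2)$, the system (1.1) has a weak solution.*

*Moreover, there is a relatively closed set $\Sigma\subset\Omega$ such that $d\in H^2_{loc}(\Omega\setminus\Sigma)$ and*
$$
\int_\Omega\mathcal D\le\langle f,u\rangle,\qquad 
\int_\Omega|\nabla d|^2+\mathcal H^1(\Sigma)\le C\big(\|f\|_{H^{-1}}^2+\|\nabla_Td_0\|^2_{L^2(\partial\Omega)}\big),
$$
*where $\nabla_T$ is the tangential gradient and $C$ depends only on $\Omega$ and the material constants. If $f$ is smooth in $\Omega$, then $(u,d)$ is smooth in $\Omega\setminus\Sigma$.*

Some singularities must be allowed, since no continuous director exists when $d_0$ has nonzero degree. The proof also applies to the simplified system, in which $W=\frac12|\nabla d|^2$, $\sigma=2A$ and $h=u\cdot\nabla d$. As far as we know, the result is new even in that case.

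The statement has three limitations. First, the star-shapedness of $\Omega$ is used to bound the elastic energy, and only there. We do not know whether it can be removed. Second, the momentum equation holds across $\Sigma$ with the integrable elastic force $-(\nabla d)^Th$, but Ericksen's identity is asserted only in $\Omega\setminus\Sigma$. Third, we do not prove regularity up to the boundary.

Let us describe the proof. We relax the constraint $|d|=1$ by the penalisation of Chen and Struwe [CS89]. For unequal Frank constants, the penalised equation still has quadratic growth in the gradient. We therefore also switch off the anisotropic part $V$, very slowly, at large gradients. This leads to the density
$$
e(v)=\frac{k_0}2|\nabla v|^2+s(|\nabla v|)V(v,\nabla v)+\frac K2\rho(v)^2,\qquad v:\Omega\to\mathbb R^3,\tag{1.5}
$$
where $K>0$ and $\rho$ is a truncated signed distance to $\mathbb S^2$. The function $s$ is a *$\kappa$-profile*, by which we mean a smooth function $s:[0,\infty)\to[0,1]$, constant near $0$, with
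$$
|ts'(t)|+|t^2s''(t)|\le\kappa.
$$
The corresponding penalised system is (2.7) below. Its solutions have the following properties.

**Theorem 1.2.** *Let $\Omega$ and the material constants be as in Theorem 1.1. There are $\varepsilon_0,C>0$, depending only on them, such that the following holds. Let $K>0$, let $s$ be an $\varepsilon_0$-profile with compact support, let $f\in H^{-1}$, and let $b:\partial\Omega\to\mathbb S^2$ be smooth. Then (2.7) has a solution $(u,h,v)\in\mathcal V\times L^2\times H^2$ with $v|_{\partial\Omega}=b$, and*
$$
\int_\Omega|\nabla u|^2+|h|^2+e(v)\le C\big(\|f\|_{H^{-1}}^2+\|\nabla_Tb\|^2_{L^2(\partial\Omega)}\big).\tag{1.6}
$$
*Furthermore, for every ball $B(x,r)\subset\Omega$,*
$$
\frac1r\int_{B(x,r)}e(v)+r\int_{B(x,r)}|h|^2\le\varepsilon_0\quad\Longrightarrow\quad r\int_{B(x,r/4)}|\nabla^2v|^2\le C.\tag{1.7}
$$

There are two main difficulties. The first is that no monotonicity formula is available for the Oseen–Frank energy, so (1.7) cannot be proved as for harmonic maps. We use instead the fact that the stress-energy tensor has positive trace in dimension three. Among the balls centred at points of concentration, we select one with almost least scaled energy. It contains a nearly straight filament, which can be bisected indefinitely. This is impossible for a map of class $H^2$.

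The second difficulty is that the elastic energy may concentrate on curves as $K\to\infty$. We do not exclude this. We show that such curves exert no force, because an incompressible fluid with square integrable stress cannot balance a force carried by a set of finite length.

We now compare with earlier work. When $f=0$ one can take $u=0$, and existence and partial regularity follow from the work of Hardt, Kinderlehrer and Lin [HKL86] on minimisers. A flow destroys this variational structure. For the steady simplified system, Bang and Wang [BW25] proved rigidity theorems and classified planar self-similar solutions. We know of no earlier existence theorem for (1.1) with general large data in dimension three.

More is known about the evolution problem. Lin and Liu [LL95] treated the simplified system with a fixed penalty. With the constraint $|d|=1$, global weak solutions exist in dimension two [LLW10, HX12]. In dimension three, Lin and Wang [LW16] constructed them for the simplified system when the director lies in a hemisphere, a condition which rules out concentration. For the Oseen–Frank energy there are strong solutions [HLW25] and the dissipative solutions of Lasarzik [Las19].

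Several of our tools have precedents. Deruelle and Lamm [DL21] combined the Chen–Struwe penalisation, Leray–Schauder theory and a uniform $\varepsilon$-regularity theorem to construct expanders of the harmonic map flow. Pohozaev identities for harmonic maps appear in [KW84]. The study of defect measures through the stress-energy tensor goes back to Lin [Lin99]. Passing to the limit despite concentration is the concentration-cancellation of DiPerna and Majda [DM88], which Kortum [Kor20] applied to planar liquid crystal flows.

The paper is organised as follows. Section 2 defines the penalised system and writes it as a fixed point problem. Section 3 proves the $\varepsilon$-regularity theorem. Section 4 contains the a priori estimates and the proof of Theorem 1.2. Section 5 removes the penalisation.

## 2. Preliminaries

We write $B_r=B(0,r)$. Balls are open. We shall use the following density theorem [AFP00, Theorem 2.56]. If $\mu$ is a Radon measure, $E$ is a Borel set, $t>0$ and $\Theta^*(x)=\limsup_{r\to0}\mu(B(x,r))/2r$, then
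$$
\Theta^*\ge t\text{ on }E\ \Longrightarrow\ \mu(E)\ge t\,\mathcal H^1(E),\qquad 
\Theta^*\le t\text{ on }E\ \Longrightarrow\ \mu(E)\le2t\,\mathcal H^1(E).\tag{2.1}
$$
We fix $\zeta\in C_c^\infty(\mathbb R^3\setminus\{0\},[0,1])$ equal to $1$ near $\mathbb S^2$.

### 2.1. Structure of the viscous terms

We regard $\nabla u$ and $h$ as the independent variables. Let $y\in\mathbb S^2$ and $\xi\perp y$, and let $G=A+\omega$ be a traceless matrix, split into its symmetric and skew parts. Set $N=\gamma_1^{-1}(\xi-\gamma_2\Pi_yAy)$. Let $S(y)[G,\xi]$ be the Leslie stress formed with $y$, $A$ and $N$, and let $R(y)[G,\xi]=N+\omega y$. Both are linear in $(G,\xi)$. The second line of (1.1) and the definition of $\sigma$ are then equivalent to
$$
h\cdot d=0,\qquad u\cdot\nabla d=R(d)[\nabla u,h],\qquad\sigma=S(d)[\nabla u,h].\tag{2.2}
$$

**Lemma 2.1.** *The maps $S$ and $R$ extend to all $y,\xi\in\mathbb R^3$, linearly in $(G,\xi)$ and with smooth bounded coefficients, in such a way that $y\cdot R(y)[G,\xi]=y\cdot\xi$ for $|y|=1$ and*
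$$
S(y)[G,\xi]:G+R(y)[G,\xi]\cdot\xi\ge c\,(|A|^2+|\xi|^2).\tag{2.3}
$$
*If $|y|=1$ and $\xi\perp y$, the left-hand side equals $\mathcal D$.*

*Proof.* For $|y|=1$ and $\xi\perp y$,
$$
S:\omega=(\alpha_2-\alpha_3)N\cdot\omega y+(\alpha_5-\alpha_6)Ay\cdot\omega y=-\xi\cdot\omega y.
$$
Hence $S:G+R\cdot\xi=S:A+N\cdot\xi=\mathcal D$, and (2.3) follows from (1.2). In general, put $\hat y=y/|y|$ and define
$$
\begin{aligned}
S(y)[G,\xi]&=\zeta(y)\,S(\hat y)[G,\Pi_{\hat y}\xi]+(1-\zeta(y))A,\\
R(y)[G,\xi]&=\zeta(y)\big(R(\hat y)[G,\Pi_{\hat y}\xi]+(\xi\cdot\hat y)\hat y\big)+(1-\zeta(y))\xi.
\end{aligned}
$$
Since $R(\hat y)[G,\Pi_{\hat y}\xi]\perp\hat y$, these maps have the stated properties. ∎

For the simplified system one takes $S=2A$ and $R=\xi$.

### 2.2. The penalised energy

Fix a smooth radial function $\rho$ on $\mathbb R^3$, constant near infinity, with $\rho(y)=|y|-1$ if $||y|-1|\le\frac14$ and $|\rho|\ge\frac14$ elsewhere. We replace $V(y,p)$ by $\zeta(y)V(y,p)$, which changes nothing near $\mathbb S^2$. For a $\kappa$-profile $s$, let
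$$
W^s(y,p)=\tfrac{k_0}2|p|^2+s(|p|)V(y,p).
$$
The form $V(y,\cdot)$ is convex, and $p:W^s_p=2W^s+|p|s'(|p|)V$. Hence there is $\kappa_0>0$ such that, for $\kappa\le\kappa_0$,
$$
W^s_{pp}\ge\tfrac{k_0}2I,\qquad|\partial_y^i\partial_p^jW^s|\le C|p|^{2-j}\quad(0\le i,j\le2),\qquad|p:W^s_p-2W^s|\le\tfrac12W^s.\tag{2.4}
$$
From now on $\kappa\le\kappa_0$. Unless stated otherwise, constants are independent of $K$ and $s$.

The penalised Oseen–Frank equation is
$$
\operatorname{div}W^s_p(v,\nabla v)-W^s_y(v,\nabla v)-K\rho(v)\nabla\rho(v)=h,\tag{2.5}
$$
with $v\in H^2_{loc}$ and $h\in L^2$. We write $q=\sqrt K\rho(v)$, so that $e(v)=W^s(v,\nabla v)+\frac12q^2$ is comparable to $|\nabla v|^2+q^2$. The stress-energy tensor is
$$
T(v)=e(v)I-(\nabla v)^TW^s_p(v,\nabla v).
$$
It belongs to $W^{1,1}_{loc}$. The chain rule and (2.4) give, for a constant $\Lambda$,
$$
\operatorname{div}T(v)=-(\nabla v)^Th,\qquad|T(v)|\le\Lambda e(v),\qquad\operatorname{tr}T(v)=3e(v)-\nabla v:W^s_p\ge\tfrac12e(v).\tag{2.6}
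$$

The class of equations (2.5) is invariant under scaling. The map $v(x_0+r\,\cdot)$ solves (2.5) with penalty $r^2K$, right-hand side $r^2h(x_0+r\,\cdot)$ and $\kappa$-profile $s(\cdot/r)$. For the rescaled map, the integrals of $e$ and $|h|^2$ over $B_1$ equal $r^{-1}\int_{B(x_0,r)}e(v)$ and $r\int_{B(x_0,r)}|h|^2$ respectively.

### 2.3. The fixed point problem

Fix $K$, a profile $s$ with compact support, and a smooth map $b:\partial\Omega\to\mathbb S^2$, extended to $b\in C^\infty(\overline\Omega,\mathbb R^3)$. The *penalised system* for $(u,h,v)\in\mathcal V\times L^2\times H^2$ is
$$
\left\{\begin{aligned}
&\int_\Omega\big(S(v)[\nabla u,h]-u\otimes u\big):\nabla\varphi+h\cdot(\varphi\cdot\nabla v)=\langle f,\varphi\rangle\quad\text{for all }\varphi\in\mathcal V,\\
&R(v)[\nabla u,h]=u\cdot\nabla v,\\
&v\text{ solves (2.5)},\qquad v|_{\partial\Omega}=b.
\end{aligned}\right.\tag{2.7}
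$$
In this subsection, $C'$ denotes constants which may depend on $K$, $s$ and $b$. Since $s$ has compact support, the functions $W^s_p-k_0p$, $W^s_y$ and $W^s_{py}$ are bounded. So is $K\rho\nabla\rho$.

Let $X=\mathcal V\times L^2\times W^{1,4}_0$. Given $(\tilde u,\tilde h,\tilde w)\in X$, put $\tilde v=b+\tilde w$. By strict convexity there is a unique $v=b+w$, with $w\in H^1_0$, such that
$$
\operatorname{div}W^s_p(\tilde v,\nabla v)=\tilde h+W^s_y(\tilde v,\nabla\tilde v)+K\rho(\tilde v)\nabla\rho(\tilde v).
$$
It satisfies
$$
\|w\|_{W^{1,4}}\le C'(1+\|\tilde h\|_{L^2}),\qquad\|w\|_{H^2}\le C'(1+\|\tilde h\|_{L^2}+\|\nabla\tilde w\|_{L^2}).\tag{2.8}
$$
The first bound is the $L^4$ estimate for the Laplacian, because $k_0\Delta w$ is the sum of $\tilde h$, a bounded function and the divergence of a bounded field. The second is the standard global estimate by difference quotients. It applies because $W^s_p(\tilde v(x),p)$ is uniformly monotone and Lipschitz in $p$, with $x$-derivative bounded by $C'|\nabla\tilde v|$.

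With this $v$, let $(u,h)\in\mathcal V\times L^2$ solve
$$
\int_\Omega S(v)[\nabla u,h]:\nabla\varphi+R(v)[\nabla u,h]\cdot\psi
=\langle f,\varphi\rangle+\int_\Omega\tilde u\otimes\tilde u:\nabla\varphi-\tilde h\cdot(\varphi\cdot\nabla v)+\psi\cdot(\tilde u\cdot\nabla v)\tag{2.9}
$$
for all $(\varphi,\psi)\in\mathcal V\times L^2$. The left-hand side is coercive, by (2.3) and the identity $2\int|A|^2=\int|\nabla u|^2$ on $\mathcal V$. The Lax–Milgram theorem therefore gives a unique solution. We set
$$
\Phi(\tilde u,\tilde h,\tilde w)=(u,h,w).
$$
Fixed points of $\Phi$ give solutions of (2.7).

**Proposition 2.2.** *The map $\Phi:X\to X$ is continuous and compact.*

*Proof.* Consider a bounded sequence in $X$. By (2.8), along a subsequence, $\tilde u$ converges in $L^4$ and $v$ converges in $W^{1,4}$, hence uniformly. The fields $(\nabla v)^T\tilde h$ are bounded in $L^{4/3}$, which embeds compactly in $H^{-1}$. Along a further subsequence, both the bilinear forms and the right-hand sides in (2.9) thus converge in norm. By uniform coercivity, $(u,h)$ converges. This proves compactness.

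By uniform monotonicity, $w$ depends continuously on $(\tilde h,\tilde w)$ in the $H^1$ norm. Interpolation with (2.8) gives continuity in $W^{1,4}$, and the continuity of $(u,h)$ follows as before. ∎

## 3. An $\varepsilon$-regularity theorem for the penalised Oseen–Frank equation

This section is local and does not involve the fluid. Its constants depend only on $k_1,k_2,k_3$.

### 3.1. An integral Bochner inequality

We first assume that the scaled energy is small on every ball.

**Proposition 3.1.** *There are $\eta,C>0$ with the following property. Let $v\in H^2_{loc}(B_1)$ solve (2.5), and suppose that $\int_{B(x,r)}e(v)\le\eta r$ for every ball $B(x,r)\subset B_1$. Then*
$$
\int_{B_{1/2}}|\nabla^2v|^2+|\nabla q|^2+Kq^2\le C\int_{B_1}e(v)+|h|^2.
$$

*Proof.* Write $e=e(v)$. We have the pointwise bound
$$
K|\rho(v)|\le C(|h|+|\nabla^2v|+e).\tag{3.1}
$$
Where $||v|-1|\le\frac14$ this follows from (2.5), since $|\nabla\rho(v)|=1$. Elsewhere $K|\rho(v)|\le4K\rho(v)^2\le8e$.

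Let $\phi(x)=(\frac34-|x|)_+$ and $Y=W^s_p(v,\nabla v)\in H^1_{loc}$, with columns $Y_j$. Multiply (2.5) by $\partial_k(\phi^2\partial_kv)$ and integrate by parts:
$$
\int\partial_kY_j\cdot\partial_j(\phi^2\partial_kv)+\int\phi^2\Big(|\nabla q|^2+K\rho(v)\nabla^2\rho(v)[\partial_kv,\partial_kv]\Big)=\int(h+W^s_y)\cdot\partial_k(\phi^2\partial_kv).
$$
By (2.4),
$$
|\nabla Y|\le C(|\nabla^2v|+e),\qquad\partial_kY_j\cdot\partial_{jk}v\ge\tfrac{k_0}2|\nabla^2v|^2-Ce|\nabla^2v|.
$$
We use (3.1) for the term containing $\nabla^2\rho$, and again to bound $Kq^2=K^2\rho(v)^2$. Young's inequality gives
$$
J:=\int\phi^2\big(|\nabla^2v|^2+|\nabla q|^2+Kq^2\big)\le C\int\phi^2e^2+C\int_{B_1}(e+|h|^2).\tag{3.2}
$$

We estimate $\int\phi^2e^2$ by Hedberg's method [Hed72]. Let $g=(|\nabla v|^2+q^2)^{1/2}$, and let $M$ be the maximal operator. For almost every $x\in B_{3/4}$ and all $r\le\phi(x)/2$, the pointwise Poincaré inequality and the hypothesis give
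$$
g(x)\le C\int_{B(x,r)}\frac{|\nabla g(z)|}{|x-z|^2}\,dz+\frac1{|B_r|}\int_{B(x,r)}g
\le\frac{C_1r}{\phi(x)}M(\phi|\nabla g|)(x)+\frac{C_1\sqrt\eta}r.
$$
If $\phi(x)g(x)\ge4C_1\sqrt\eta$, we may choose $r=2C_1\sqrt\eta/g(x)$. Otherwise $\phi g^2\le4C_1\sqrt\eta\,g$ at $x$. In both cases
$$
\phi g^2\le C\sqrt\eta\,\big(M(\phi|\nabla g|)+g\big).
$$
The maximal theorem yields $\int\phi^2e^2\le C\eta\,(J+\int_{B_1}e)$. Since $J$ is finite, this term can be absorbed in (3.2) when $\eta$ is small. ∎

We fix this $\eta$. A ball $B(x,r)$ is called *bad* for $v$ if $\int_{B(x,r)}e(v)>\eta r$.

### 3.2. Blow-up at small energy

The next lemma shows that, when the energy tends to zero, the concentrated part of the stress is in equilibrium on its own.

**Lemma 3.2.** *Let $D$ be a bounded convex open set, and let $D_n$ be open sets which eventually contain each compact subset of $D$. Let $v_n\in H^2_{loc}(D_n)$ solve (2.5) with data $K_n,s_n,h_n$, where $s_n$ is a $\kappa_n$-profile and $\kappa_n\to0$. Suppose that, for positive numbers $\lambda_n\to0$,*
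$$
\int_{D_n}e(v_n)=O(\lambda_n),\qquad\int_{D_n}|h_n|^2=o(\lambda_n),
$$
*and that $\lambda_n^{-1}e(v_n)\,dx\rightharpoonup\mu$ and $\lambda_n^{-1}T(v_n)\,dx\rightharpoonup\mathcal T$ as measures in $D$. Let $Z\subset D$ be a relatively closed Lebesgue null set. Assume that each point of $D\setminus Z$ has a neighbourhood which contains no bad ball of $v_n$ for large $n$.*

*Then $\mu-\mu\llcorner Z$ has a density which is smooth in all of $D$, and $\operatorname{div}(\mathcal T\llcorner Z)=0$ in $D$.*

*Proof.* Let $y_n$ be the mean of $v_n$ over a fixed ball compactly contained in $D$. Put
$$
w_n=\lambda_n^{-1/2}(v_n-y_n),\qquad\hat q_n=\lambda_n^{-1/2}\sqrt{K_n}\,\rho(v_n).
$$
After passing to a subsequence, $w_n\rightharpoonup w$ in $H^1_{loc}(D)$, $\hat q_n\rightharpoonup\hat q$ in $L^2_{loc}(D)$, and
$$
y_n\to y\in\mathbb R^3\cup\{\infty\},\quad v_n\to y\ \text{a.e.},\quad K_n\to K\in[0,\infty],\quad s_n(\sqrt{\lambda_n})\to s_\infty.
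$$
We set $V(\infty,\cdot)=0$ and $\nabla\rho(\infty)=0$, and define the positive definite quadratic form
$$
W_0(p)=\tfrac{k_0}2|p|^2+s_\infty V(y,p).
$$
Since $|s_n(t\sqrt{\lambda_n})-s_n(\sqrt{\lambda_n})|\le\kappa_n|\log t|$, the difference
$$
\lambda_n^{-1/2}W^{s_n}_p(v_n,\nabla v_n)-W_0'(\nabla w_n)
$$
tends to zero locally in measure. It is bounded in $L^2$, so its first term converges weakly to $W_0'(\nabla w)$. Also, $\lambda_n^{-1/2}(|\nabla v_n|^2+|h_n|)\to0$ in $L^1_{loc}(D)$.

By Proposition 3.1, $\nabla w_n$ and $\hat q_n$ are bounded in $H^1_{loc}(D\setminus Z)$, and $K_n\hat q_n^2$ is bounded in $L^1_{loc}(D\setminus Z)$. Thus $\nabla w_n$ and $\hat q_n$ converge strongly in $L^2_{loc}(D\setminus Z)$. On $D\setminus Z$, the measures $\mu$ and $\mathcal T$ therefore have the densities
$$
e_0=W_0(\nabla w)+\tfrac12\hat q^2,\qquad T_0=e_0I-(\nabla w)^TW_0'(\nabla w).
$$
We claim that $w$ and $\hat q$ are smooth in $D$ and that $\operatorname{div}T_0=0$ in $D$.

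Suppose first that $K<\infty$, and put $a=\sqrt K\,\nabla\rho(y)$. We pass to the limit in the identity $\nabla\hat q_n=\sqrt{K_n}(\nabla w_n)^T\nabla\rho(v_n)$, and in (2.5) divided by $\sqrt{\lambda_n}$. This gives
$$
\hat q=a\cdot w+\text{const},\qquad\operatorname{div}W_0'(\nabla w)=\hat q\,a\quad\text{in }D.
$$
The system is strongly elliptic with constant coefficients, so $w$ is smooth. Moreover, $\operatorname{div}T_0=-(\nabla w)^T(\operatorname{div}W_0'(\nabla w)-\hat qa)=0$.

Suppose now that $K=\infty$. Then $\rho(v_n)\to0$ in $L^2_{loc}$, so $y\in\mathbb S^2$. The bound on $K_n\hat q_n^2$ shows that $\hat q=0$ off the null set $Z$. The functions $\hat q_n/\sqrt{K_n}$ tend to zero, and their gradients converge weakly to $\nabla(y\cdot w)$. Hence $y\cdot w$ is constant. Test (2.5) with $\lambda_n^{-1/2}\zeta(v_n)\,v_n\times\varphi$, where $\varphi\in C_c^\infty(D,\mathbb R^3)$. The penalty term vanishes because $\rho$ is radial, and in the limit
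$$
\Pi_y\operatorname{div}W_0'(\nabla w)=0\quad\text{in }D.
$$
This is a strongly elliptic system for $\Pi_yw$, so $w$ is smooth. Since $\partial_iw\perp y$, we again have $\operatorname{div}T_0=0$. The claim is proved.

Finally, $\operatorname{div}\mathcal T=0$ by (2.6), because $\|\nabla v_n\|_{L^2}\|h_n\|_{L^2}=o(\lambda_n)$. Therefore $\mathcal T\llcorner Z=\mathcal T-T_0\,dx$ is divergence-free, and $\mu-\mu\llcorner Z=e_0\,dx$. ∎

### 3.3. Geometry of balanced sets

Let $D\subset\mathbb R^3$ be open. A *balanced set* in $D$ is a triple $(Z,\nu,\tau)$, where $Z\subset D$ is relatively closed, $\nu$ is a finite measure carried by $Z$, and $\tau$ is a matrix-valued measure, such that
$$
\operatorname{div}\tau=0,\qquad|\tau|\le\Lambda\nu,\qquad\operatorname{tr}\tau\ge\tfrac12\nu,\qquad\liminf_{r\to0}\frac{\nu(B(x,r))}r\ge1\quad\text{for all }x\in Z.
$$
By (2.1),
$$
\nu\ge\tfrac12\mathcal H^1\llcorner Z.\tag{3.3}
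$$
We shall use the following observation repeatedly. If $D'\subset D$ is open and $Y$ is relatively open and closed in $Z\cap D'$, then $\tau\llcorner Y$ is divergence-free in $D'$. Indeed, near each point it equals either $\tau$ or $0$.

A *cylinder of size $\ell$* is an open circular cylinder of length $2\ell$ and radius $2\ell$, with arbitrary axis.

**Lemma 3.3.** *Let $(Z,\nu,\tau)$ be balanced in $D$, let $x\in Z$, and let $B=B(x,r)\subset D$. Then $\nu(B)\ge r$. If equality holds, there is a point of $Z\cap B$ and there are cylinders $Q_\ell$ of size $\ell$ centred at this point such that*
$$
\limsup_{\ell\to0}\ell^{-1}\nu(\overline{Q_\ell})\le1.
$$

*Proof.* We claim that for $0<t<r$ the sphere $\partial B(x,t)$ contains at least two points of $Z$. Otherwise $Z\cap\partial B(x,t)\subset\{z_0\}$ for some point $z_0$ of the sphere. Put $Y=Z\cap B(x,t)$. The measure $\tau\llcorner Y$ has compact support and is divergence-free in $\mathbb R^3\setminus\{z_0\}$.

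Test it with $\chi(|z-z_0|/\epsilon)(z-z_0)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The gradients of these fields are bounded and converge to $I$ on $Y$ as $\epsilon\to0$. Thus $\operatorname{tr}\tau(Y)=0$, so $\nu(Y)=0$. This contradicts the density bound at $x$ and proves the claim.

The distance to $x$ is $1$-Lipschitz, so by [Fed69, 2.10.11],
$$
\mathcal H^1(Z\cap B)\ge\int_0^r\#\big(Z\cap\partial B(x,t)\big)\,dt\ge2r.
$$
Together with (3.3), this gives $\nu(B)\ge r$. If equality holds, then $\nu=\frac12\mathcal H^1\llcorner Z$ in $B$.

Assume equality, and let $\Gamma$ be the connected component of $x$ in the compact set $Z\cap\overline{B(x,r/2)}$. It meets $\partial B(x,r/2)$. Otherwise $x$ would lie in a compact set $Y\subset B(x,r/2)$ which is open in $Z$, and testing $\tau\llcorner Y$ with the position vector would give $\nu(Y)=0$.

Hence $\Gamma$ is a continuum with $0<\mathcal H^1(\Gamma)<\infty$. Such a continuum is countably rectifiable [Fal85, Theorem 3.14]. At $\mathcal H^1$-almost every $z\in\Gamma$, the set $\Gamma$ has an approximate tangent line $L$ and $Z\setminus\Gamma$ has density zero [AFP00, Chapter 2]. At such a point, $\ell^{-1}\nu(z+\ell\,\cdot)\rightharpoonup\frac12\mathcal H^1\llcorner L$. The cylinders centred at $z$ with axis parallel to $L$ have the required property. ∎

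The next lemma says that a balanced set of almost least mass runs along the cylinder. We write $x=(x_1,x')$.

**Lemma 3.4.** *There is $\delta=\delta(\Lambda)\in(0,\frac1{100})$ with the following property. Let $(Z,\nu,\tau)$ be balanced in $Q=\{|x_1|<1,\ |x'|<2\}$. If $\nu(Q)\le1+\delta$ and $Z$ meets $\overline{B_\delta}$, then $Z$ meets both discs $\{x_1=\pm\frac12,\ |x'|<1\}$.*

*Proof.* By Lemma 3.3, for $\delta<t\le1$,
$$
\nu(B_t)\ge t-\delta,\qquad\nu(Q\setminus B_t)\le1-t+2\delta.\tag{3.4}
$$
Let $Q'=\{|x_1|<1-3\delta,\ |x'|<\frac32\}$. If $x\in Z\cap Q'$ and $|x|\ge1+3\delta$, then $B(x,3\delta)\subset Q\setminus B_1$. This ball has mass at least $3\delta$, which contradicts (3.4). Therefore
$$
Z\cap Q'\subset B_{1+3\delta}.\tag{3.5}
$$
In particular, every point of $Z\cap Q'$ with $|x_1|=\frac12$ has $|x'|<1$.

Suppose that $Z\cap Q'$ misses the plane $\{x_1=a\}$, where $a=\frac12$ or $a=-\frac12$. The sets
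$$
Y_\pm=Z\cap Q'\cap\{\pm(x_1-a)>0\}
$$
are then open and closed in $Z\cap Q'$. Choose $0\le\chi\le1$ with $\chi(t)=1$ for $|t|\le1-8\delta$, $\chi(t)=0$ for $|t|\ge1-4\delta$, and $|\chi'|\le\delta^{-1}$. By (3.5), we may test $\tau\llcorner Y_\pm$ with $\chi(x_1)(x\mp e_1)$.

At the points of $Y_\pm$ where $\chi'(x_1)\ne0$, we have $\pm x_1\ge1-8\delta$. Hence $|x\mp e_1|^2\le23\delta$ there, by (3.5). These points lie outside $B_{1-8\delta}$, so their total mass is at most $10\delta$. Adding the two identities and using (3.4), we obtain
$$
\tfrac12(1-9\delta)\le\int_{Q'}\chi(x_1)\,d\operatorname{tr}\tau\le\Lambda\,\delta^{-1}\sqrt{23\delta}\cdot10\delta.
$$
This is false for small $\delta$. ∎

### 3.4. Small energy at one scale

**Theorem 3.5.** *There are $\varepsilon_0\in(0,\kappa_0]$ and $C>0$ with the following property. Let $v\in H^2(B_1)$ solve (2.5) for some $K>0$ and some $\varepsilon_0$-profile $s$. If*
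$$
\int_{B_1}e(v)+|h|^2\le\varepsilon_0,
$$
*then $B_{1/2}$ contains no bad ball, and*
$$
\int_{B_{1/4}}|\nabla^2v|^2\le C\int_{B_1}e(v)+|h|^2.
$$

*Proof.* The estimate follows from the first assertion and Proposition 3.1. Suppose the first assertion fails. Then there are $\varepsilon_n\to0$ and solutions $v_n$, with $\varepsilon_n$-profiles and $\int_{B_1}e(v_n)+|h_n|^2\le\varepsilon_n$, each of which has a bad ball in $B_{1/2}$.

Since $e(v_n)\in L^3(B_1)$, Hölder's inequality shows that, for each fixed $n$,
$$
\text{the radii of the bad balls of }v_n\text{ in }B_1\text{ have a positive lower bound.}\tag{3.6}
$$
Call $B(z,r)\subset B_1$ *admissible* if $B(z,r')$ is bad for $v_n$ for some $r'\le r$. Define
$$
\lambda_n=\inf\Big\{\frac1r\int_{B(z,r)}e(v_n)+\sqrt{\varepsilon_n}\,r\ :\ B(z,r)\text{ admissible}\Big\}.
$$
By (3.6), $\lambda_n>0$. There is an admissible ball of radius $\frac12$, so $\lambda_n\le2\varepsilon_n+\sqrt{\varepsilon_n}\to0$. Choose admissible balls $B^n$, of radii $r_n$, such that
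$$
\frac1{r_n}\int_{B^n}e(v_n)+\sqrt{\varepsilon_n}\,r_n\le\Big(1+\frac1n\Big)\lambda_n.\tag{3.7}
$$

We shall use the following blow-up twice. Let $U_n\subset B^n$ be a sequence of balls of radius $\ell_n$, or of cylinders of size $\ell_n$, with
$$
\int_{U_n}e(v_n)\le2\lambda_n\ell_n.
$$
Then $\ell_n\le r_n$. Translate the centre of $U_n$ to the origin and dilate by $\ell_n^{-1}$. This gives solutions $\tilde v_n$, with right-hand sides $\tilde h_n$, on domains $D_n$. Let $Z_n$ be the set of centres of the bad balls of $\tilde v_n$ contained in $D_n$. The radii of these balls are at most $2\lambda_n/\eta$, which tends to zero.

We pass to a subsequence along which:

- $D_n$ converges to a unit ball or a cylinder of size one, denoted by $D$;
- $\lambda_n^{-1}e(\tilde v_n)\,dx\rightharpoonup\mu$ and $\lambda_n^{-1}T(\tilde v_n)\,dx\rightharpoonup\mathcal T$ in $D$;
- the closures of the $Z_n$ converge in the Hausdorff distance to a compact set, whose intersection with $D$ we denote by $Z$.

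In both applications the sets $Z_n$ are nonempty.

**Claim 1.** *The triple $(Z,\mu\llcorner Z,\mathcal T\llcorner Z)$ is balanced in $D$, and $\mu-\mu\llcorner Z$ has a locally bounded density.*

Let $x\in Z$ and $\overline{B(x,t)}\subset D$, and choose $z_n\in Z_n$ with $z_n\to x$. For $t'<t$ and large $n$, the ball $B(z_n,t')$ lies in $B(x,t)$ and is the image of an admissible ball. By the definition of $\lambda_n$ and by (3.7),
$$
\int_{B(z_n,t')}e(\tilde v_n)\ge t'\big(\lambda_n-\sqrt{\varepsilon_n}\,\ell_nt'\big)\ge\lambda_nt'(1-2t').
$$
Hence $\mu(\overline{B(x,t)})\ge t(1-2t)$. By (2.1), $\mathcal H^1(Z)<\infty$, so $Z$ is a null set. Moreover,
$$
\int_{D_n}|\tilde h_n|^2\le\ell_n\varepsilon_n\le2\sqrt{\varepsilon_n}\,\lambda_n=o(\lambda_n).
$$
All the hypotheses of Lemma 3.2 are satisfied. Thus $\mathcal T\llcorner Z$ is divergence-free and $\mu-\mu\llcorner Z$ has a locally bounded density. The lower density bound therefore passes from $\mu$ to $\mu\llcorner Z$. The remaining two inequalities follow from (2.6). This proves Claim 1.

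Let $\delta$ be as in Lemma 3.4. Call a cylinder $Q\subset B^n$ of size $\ell$ *light* if
$$
\int_Qe(v_n)\le(1+\delta)\lambda_n\ell
$$
and $Q$ contains a bad ball of $v_n$ whose centre is within $\delta\ell$ of the centre of $Q$.

**Claim 2.** *Along a subsequence, light cylinders exist.*

Apply Claim 1 with $U_n=B^n$. Then $0\in Z$, and $\mu(B_1)\le1$ by (3.7). We are in the case of equality in Lemma 3.3. Since $\mu-\mu\llcorner Z$ has a locally bounded density, there is a cylinder $Q$ of some size $\ell$, centred at a point of $Z$, with
$$
\overline Q\subset B_1,\qquad\mu(\overline Q)<(1+\delta)\ell.
$$
For large $n$, we have $\int_Qe(\tilde v_n)\le(1+\delta)\lambda_n\ell$. The centre of $Q$ is a limit of centres of bad balls whose radii tend to zero. Scaling back proves Claim 2.

By (3.6), for each $n$ the sizes of the light cylinders have a positive infimum. Choose a light cylinder $Q_n$ whose size $\ell_n$ is less than twice this infimum, and apply Claim 1 with $U_n=Q_n$. The resulting balanced set meets $\overline{B_\delta}$ and has mass at most $1+\delta$. The notion of a balanced set is invariant under rotations, so Lemma 3.4 applies. It gives points $x^\pm\in Z$ with axial coordinates $\pm\frac12$, at distance less than $1$ from the axis of $D$.

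Choose $x_n^\pm\to x^\pm$ whose axial coordinates in $D_n$ are exactly $\pm\frac12$. Let $Q_n^\pm$ be the cylinders of size $\frac12$ centred at $x_n^\pm$ and parallel to $D_n$. For large $n$ they are disjoint subsets of $D_n$. One of them therefore satisfies
$$
\int_{Q_n^\pm}e(\tilde v_n)\le\tfrac12(1+\delta)\lambda_n.
$$
Since $x^\pm\in Z$, for large $n$ each of them contains a bad ball whose centre is within $\delta/2$ of $x_n^\pm$. Scaling back, we obtain a light cylinder of size $\ell_n/2$. This contradicts the choice of $Q_n$. ∎

## 4. A priori estimates for penalised steady flows

### 4.1. The dissipation estimate

**Proposition 4.1.** *The set of $z\in X$ such that $z=t\Phi(z)$ for some $t\in[0,1]$ is bounded. If $z=(\tilde u,\tilde h,\tilde w)$ is such a point, then*
$$
\|\nabla\tilde u\|_{L^2}+\|\tilde h\|_{L^2}\le C\|f\|_{H^{-1}},\tag{4.1}
$$
*with $C$ independent of $K$, $s$ and $b$.*

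*Proof.* Multiply (2.9) by $t$ and take $(\varphi,\psi)=(\tilde u,\tilde h)$. The convective term vanishes, and the two terms containing $\nabla v$ cancel. Hence
$$
\int_\Omega S(v)[\nabla\tilde u,\tilde h]:\nabla\tilde u+R(v)[\nabla\tilde u,\tilde h]\cdot\tilde h=t\langle f,\tilde u\rangle.\tag{4.2}
$$
Now (4.1) follows from (2.3). The first inequality in (2.8) then bounds $\tilde w=tw$ in $W^{1,4}$. ∎

### 4.2. The elastic energy estimate

The dissipation estimate controls $h$ but not $\nabla v$. This is where the shape of $\Omega$ is used.

**Proposition 4.2.** *Let $\Omega$ be strictly star-shaped. If $v\in H^2(\Omega)$ solves (2.5) and $v|_{\partial\Omega}=b$ takes values in $\mathbb S^2$, then*
$$
\int_\Omega e(v)\le C\int_\Omega|h|^2+C\int_{\partial\Omega}|\nabla_Tb|^2.
$$

*Proof.* Since $T=T(v)\in W^{1,1}(\Omega)$, (2.6) gives the Pohozaev identity
$$
\int_\Omega\operatorname{tr}T=\int_{\partial\Omega}x\cdot T\mathbf n+\int_\Omega h\cdot(x\cdot\nabla v).
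$$
On $\partial\Omega$ we have $\rho(v)=0$ and $\nabla v=\nabla_Tb+\partial_{\mathbf n}v\otimes\mathbf n$. Using (2.4) and $\min_{\partial\Omega}x\cdot\mathbf n>0$, we find
$$
\begin{aligned}
x\cdot T\mathbf n&=(x\cdot\mathbf n)\big(W^s-\nabla v:W^s_p\big)+O(|\nabla_Tb||\nabla v|)\\
&\le-c|\nabla v|^2+C|\nabla_Tb||\nabla v|\le C|\nabla_Tb|^2.
\end{aligned}
$$
The result follows from $\operatorname{tr}T\ge\frac12e(v)$ and Young's inequality. ∎

### 4.3. Proof of Theorem 1.2

The Leray–Schauder theorem [GT01, Theorem 11.3] states that a continuous compact map $\Phi$ of a Banach space into itself has a fixed point, provided that the solutions of $z=t\Phi(z)$, $t\in[0,1]$, form a bounded set. By Propositions 2.2 and 4.1, the system (2.7) therefore has a solution. Estimate (1.6) follows from (4.1) and Proposition 4.2. The implication (1.7) is Theorem 3.5 after scaling. ∎

## 5. Proof of Theorem 1.1

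We begin with the lemma which disposes of the concentrated force.

**Lemma 5.1.** *Let $m$ be a finite $\mathbb R^3$-valued measure on $\Omega$, carried by a Borel set $\Sigma$ with $\mathcal H^1(\Sigma)<\infty$. Suppose that, for some $F\in L^2(\Omega)$ and $g\in L^1(\Omega)$,*
$$
\int\varphi\cdot dm=\int_\Omega F:\nabla\varphi+g\cdot\varphi
$$
*for all divergence-free $\varphi\in C_c^\infty(\Omega,\mathbb R^3)$. Then $m=0$.*

*Proof.* We first construct a test field in the shape of a thin jet with a slow return flow. For $0<t<\frac18$, choose a radial function $\gamma\in C_c^\infty(\{|x'|<\frac12\})$ such that
$$
\gamma=1\ \text{on }\{|x'|\le t\},\qquad\gamma\ge-C_0t^2,\qquad\int_{\mathbb R^2}\gamma=0,
$$
where $C_0$ is an absolute constant. The planar field $\Gamma(x')=x'|x'|^{-2}\int_0^{|x'|}\gamma(r)r\,dr$ is smooth and compactly supported, and $\operatorname{div}\Gamma=\gamma$. Let $\beta\in C_c^\infty((-\frac12,\frac12),[0,1])$ equal $1$ on $[-\frac14,\frac14]$. Then
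$$
\varphi(x)=\big(\beta(x_1)\gamma(x'),\,-\beta'(x_1)\Gamma(x')\big)
$$
is divergence-free and supported in $B_1$, and $\varphi\cdot e_1\ge\mathbf 1_{B_t}-C_0t^2$. Fix $t$ so that $C_0t\le\frac14$.

Write $m=\xi|m|$ with $|\xi|=1$. The measure $|m|$ is singular with respect to Lebesgue measure. By the Besicovitch differentiation theorem, for $|m|$-almost every $x$ the quantity $M(r)=|m|(B(x,r))$ satisfies
$$
\int_{B(x,r)}|\xi-\xi(x)|\,d|m|+\int_{B(x,r)}\big(|F|^2+|g|\big)=o(M(r))\qquad\text{as }r\to0.
$$
Fix such a point and rotate so that $\xi(x)=e_1$. Testing with $\varphi((\cdot-x)/r)$ gives
$$
M(tr)-C_0t^2M(r)\le o(M(r))+Cr^{1/2}\Big(\int_{B(x,r)}|F|^2\Big)^{1/2}=o(M(r)+r).
$$
Thus $a(r)=M(r)/r$ satisfies $a(tr)\le\frac12a(r)+o(1)$ for small $r$. Iteration shows that $a(r)\to0$.

The upper $1$-density of $|m|$ therefore vanishes $|m|$-almost everywhere. Since $\mathcal H^1(\Sigma)<\infty$, (2.1) gives $|m|(\Sigma)=0$. ∎

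*Proof of Theorem 1.1.* Smooth maps from a closed surface to $\mathbb S^2$ are dense in $H^1$ [SU83, Section 4]. Choose smooth $b_n:\partial\Omega\to\mathbb S^2$ with $b_n\to d_0$ in $H^1(\partial\Omega)$. Let $K_n=n$, and let $s_n$ be a compactly supported $\varepsilon_0$-profile equal to $1$ on $[0,n]$. For instance, take $s_n(t)=\chi(L_n^{-1}\log t)$ with $L_n$ large, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

Let $(u_n,h_n,v_n)$ be given by Theorem 1.2. By (1.6), along a subsequence,
$$
u_n\rightharpoonup u\ \text{in }\mathcal V,\qquad h_n\rightharpoonup h\ \text{in }L^2,\qquad v_n\rightharpoonup d\ \text{in }H^1,
$$
with $u_n\to u$ in $L^4$ and $v_n\to d$ almost everywhere. We may also assume that, as measures in $\Omega$,
$$
e(v_n)\,dx\rightharpoonup\mu,\qquad(\nabla v_n)^Th_n\,dx\rightharpoonup(\nabla d)^Th\,dx+m,
$$
where $\mu$ and $m$ are finite. The trace of $d$ is $d_0$, and $|d|=1$ because $\int\rho(v_n)^2\to0$. Both $\int|\nabla d|^2$ and $\mu(\Omega)$ are bounded by $C(\|f\|_{H^{-1}}^2+\|\nabla_Td_0\|_{L^2}^2)$.

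*Step 1: the singular set.* Choose $r_0>0$ with $r_0\sup_n\|h_n\|_{L^2}^2\le\varepsilon_0/2$, and let
$$
\Sigma=\Big\{x\in\Omega:\ \mu\big(\overline{B(x,r)}\big)\ge\frac{\varepsilon_0r}2\ \text{ for all }0<r<\min\{r_0,\operatorname{dist}(x,\partial\Omega)\}\Big\}.
$$
This set is relatively closed, and $\mathcal H^1(\Sigma)\le4\mu(\Omega)/\varepsilon_0$ by (2.1). If $x\notin\Sigma$, the hypothesis of (1.7) holds on some fixed ball around $x$ for all large $n$. Hence $v_n$ is bounded in $H^2_{loc}(\Omega\setminus\Sigma)$. It follows that $d\in H^2_{loc}(\Omega\setminus\Sigma)$ and that $v_n\to d$ in $W^{1,4}_{loc}(\Omega\setminus\Sigma)$. In particular, $m$ is carried by $\Sigma$.

*Step 2: the director equation.* The coefficients of $S(v_n)$ and $R(v_n)$ converge boundedly almost everywhere. Therefore
$$
S(v_n)[\nabla u_n,h_n]\rightharpoonup S(d)[\nabla u,h],\qquad R(v_n)[\nabla u_n,h_n]\rightharpoonup R(d)[\nabla u,h]\quad\text{in }L^2.
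$$
Also $u_n\cdot\nabla v_n\rightharpoonup u\cdot\nabla d$ in $L^{4/3}$, so $R(d)[\nabla u,h]=u\cdot\nabla d$. Taking the scalar product with $d$ and using Lemma 2.1 gives $h\cdot d=0$. By (2.2), the second line of (1.1) holds and $S(d)[\nabla u,h]$ is the Leslie stress $\sigma$.

Next, test (2.5) with $v_n\times\varphi$, where $\varphi\in C_c^\infty(\Omega\setminus\Sigma,\mathbb R^3)$. The penalty term vanishes, and the strong convergence from Step 1 gives (1.3) for such $\varphi$.

For general $\varphi\in C_c^\infty(\Omega,\mathbb R^3)$, the compact set $\Sigma\cap\operatorname{supp}\varphi$ has finite $\mathcal H^1$ measure, and hence zero $H^1$ capacity [EG92, Section 4.7]. So there are smooth functions $0\le\chi_j\le1$, equal to $1$ near this set, with $\chi_j\to0$ in $H^1$ and almost everywhere. Apply (1.3) to $(1-\chi_j)\varphi$ and let $j\to\infty$. Since $W_p(d,\nabla d)\in L^2$ and the terms without $\nabla\chi_j$ are dominated by an integrable function, we obtain (1.3) for $\varphi$.

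*Step 3: the momentum equation.* Passing to the limit in the first line of (2.7), we find that for divergence-free $\varphi\in C_c^\infty(\Omega,\mathbb R^3)$,
$$
\int_\Omega(\sigma-u\otimes u):\nabla\varphi+h\cdot(\varphi\cdot\nabla d)+\int\varphi\cdot dm=\langle f,\varphi\rangle.
$$
Here $\sigma-u\otimes u\in L^2$, $(\nabla d)^Th\in L^1$, and $f$ is the divergence of an $L^2$ field. Lemma 5.1 gives $m=0$, which is (1.4). Thus $(u,d,h)$ is a weak solution.

The integrand in (4.2) is a nonnegative quadratic form in $(\nabla u_n,h_n)$, whose coefficients converge boundedly almost everywhere. Weak lower semicontinuity and Lemma 2.1 give $\int_\Omega\mathcal D\le\langle f,u\rangle$.

*Step 4: smoothness.* Assume that $f$ is smooth. All spaces in this step are local spaces on $\Omega\setminus\Sigma$, where $d\in H^2\subset W^{1,6}\cap C^{0,1/2}$.

Inserting $N=u\cdot\nabla d-\omega d$ in the Leslie stress, we write
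$$
\sigma=L(d)\nabla u+L_1(d)(u\cdot\nabla d),
$$
with smooth coefficients. Here $L(y)G=S(y)[G,\xi]$, where $\xi\perp y$ is determined by $R(y)[G,\xi]=0$. By (2.3), $L(y)G:G\ge c|A|^2$ for traceless $G$. Since $\operatorname{div}(\nabla u)^T=0$, we may replace $L(y)G$ by $\tilde L(y)G=L(y)G-\frac c2G^T$, which satisfies $\tilde L(y)G:G\ge\frac c2|G|^2$ for traceless $G$. So $u$ solves the uniformly elliptic Stokes system
$$
-\operatorname{div}(\tilde L(d)\nabla u)+\nabla P=f-(\nabla d)^Th+\operatorname{div}\big(L_1(d)(u\cdot\nabla d)-u\otimes u\big),\qquad\operatorname{div}u=0.\tag{5.1}
$$
Let $a^{jk}(y)=W_{p_jp_k}(y,\cdot)$. From (1.3) and the identity $d\cdot\partial_{jk}d=-\partial_jd\cdot\partial_kd$, we obtain the strongly elliptic system
$$
\big(\Pi_da^{jk}(d)\Pi_d+\delta^{jk}d\otimes d\big)\partial_{jk}d=h+E(d)[\nabla d,\nabla d],\tag{5.2}
$$
where $E$ is smooth. By (1.1), $h$ is a linear combination of $\nabla u$ and $u\cdot\nabla d$, with coefficients smooth in $d$.

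The leading coefficients of (5.1) and (5.2) are Hölder continuous, so interior $L^r$ regularity holds for $2\le r<\infty$. That is, a right-hand side in $W^{-1,r}$ in (5.1) gives $u\in W^{1,r}$, and a right-hand side in $L^r$ in (5.2) gives $d\in W^{2,r}$; see [ADN64, GM82, DK19].

Initially $u\cdot\nabla d$ and $u\otimes u$ lie in $L^3$, and $(\nabla d)^Th\in L^{3/2}\subset W^{-1,3}$. Thus $u\in W^{1,3}$, then $h\in L^3$, and then $d\in W^{2,3}$. Now $u$ and $\nabla d$ belong to every $L^r$, and $(\nabla d)^Th$ belongs to every $W^{-1,r}$. Repeating the argument gives $u,\nabla d\in W^{1,r}$ for all $r<\infty$.

Finally, suppose that $u,\nabla d\in W^{k,r}$ for some $k\ge1$ and all $r<\infty$. Differentiating (5.1) gives $u\in W^{k+1,r}$. Hence $h\in W^{k,r}$, and (5.2) gives $\nabla d\in W^{k+1,r}$. By induction, $u$ and $d$ are smooth in $\Omega\setminus\Sigma$. ∎

**Remark 5.2.** The shape of $\Omega$ enters only through Proposition 4.2. In any bounded smooth domain, the penalised system has solutions satisfying (4.1) and (1.7). If a sequence of them, chosen as above, has bounded elastic energy, then a subsequence converges to a partially regular weak solution of (1.1).
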